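# Dispersion for periodic Schrödinger operators: the exact law on the line and generic failure in higher dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $d\ge2$, a Baire-generic smooth potential periodic under the cubic lattice admits no power-law dispersive estimate and no global Strichartz estimate, whatever weights and loss of derivatives are allowed. On the line, we determine $\|e^{-itH}\|_{L^1\to L^\infty}$ up to constants, at every time and for every periodic measure potential. For the Kronig–Penney model this norm is finite exactly when the time satisfies a Brjuno-type condition, while the $L^{p'}\to L^p$ estimates with $p<\infty$ hold at all times. This settles a problem of Kaminaga and Mine.

## 1. Introduction

Let $H=-\Delta+V$ on $L^2(\mathbb R^d)$, with $V$ real and periodic. The spectrum is absolutely continuous [Th], so solutions of the Schrödinger equation decay locally. We ask whether they decay at a definite rate. Throughout, $t>0$, $\|\cdot\|_{p\to q}$ is the $L^p\to L^q$ operator norm, and
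$$\varrho(t)=t^{-1/2}+t^{-1/3}.$$

### Previous results

For $d=1$, the bound $\|e^{-itH}\|_{1\to\infty}\lesssim\varrho(t)$ is due to Firsova [Fi] for finite-gap potentials and to Cuccagna [Cu] for smooth periodic potentials. Cuccagna and Visciglia [CV] deduced Strichartz estimates. Cuccagna's proof needs the spectral gaps to shrink quickly.

The gaps of the Kronig–Penney model do not shrink. Kaminaga and Mine [KM] proved $t^{-1/3}$ decay on each sufficiently high band of that model, and left the full propagator open. Recent work treats discrete periodic operators [DFY], discrete limit-periodic operators [BDFY] and decaying arrays of delta potentials [DDL].

For $d\ge2$, smooth separable potentials give the rate $t^{-d/3}$ by taking tensor products. To my knowledge, neither a general power-law estimate nor a counterexample was known; see the discussion in [KK].

### New results

**Theorem A.** *Let $d\ge2$. There is a dense $G_\delta$ set of $V\in C^\infty(\mathbb R^d/2\pi\mathbb Z^d;\mathbb R)$ with the following property. For a dense $G_\delta$ set of Schwartz functions $f$,*
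$$\int_0^\infty\|\langle x\rangle^{-\ell}e^{-itH}f\|_2^q\,dt=\infty\qquad\text{for all }\ell,q\in[1,\infty).\tag{1.1}$$
*In particular, for all $2\le p\le\infty$, $\varepsilon>0$ and $1\le q<\infty$,*
$$\limsup_{t\to\infty}t^\varepsilon\|e^{-itH}f\|_p=\infty,\qquad e^{-itH}f\notin L^q_tL^p_x .$$

Thus Cuccagna's theorem does not extend to higher dimensions with any exponent. The construction uses arbitrarily high energies and the arithmetic of the cubic lattice. It does not address analytic potentials, general lattices or a fixed energy window.

Now let $d=1$ and let $V$ be a real $1$-periodic Radon measure. Define $H$ by the form $\int|u'|^2dx+\int|u|^2dV$ on $H^1(\mathbb R)$. Put $v_n=\int_{[0,1)}e^{-2\pi inx}dV$. With the Bessel functions $J_0,J_1$, define two elements of $L^2(\mathbb R/2\mathbb Z)$:
$$A_t(z)=\sum_{n\ne0}\frac{|v_n|J_1(t|v_n|)}{|n|}e^{-i\pi^2n^2t+i\pi nz},\qquad B_t(z)=\sum_{n\ne0}\frac{v_nJ_0(t|v_n|)}{|n|}e^{-i\pi^2n^2t+i\pi nz}.$$

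**Theorem B.** *Suppose $V$ is not a constant. For all $t>0$, with constants depending only on $V$ and $p$,*
$$\|e^{-itH}\|_{1\to\infty}\asymp\varrho(t)+\|A_t\|_\infty+\|B_t\|_\infty,\tag{1.2}$$
$$\|e^{-itH}\|_{L^1\to \mathrm{BMO}}\lesssim\varrho(t),\qquad\|e^{-itH}\|_{p'\to p}\asymp\varrho(t)^{1-2/p}\quad(2\le p<\infty).\tag{1.3}$$
*Both sides of (1.2) may be infinite.*

Since $|J_0(u)|+|J_1(u)|\lesssim u^{-1/3}$, we get $\|e^{-itH}\|_{1\to\infty}\asymp\varrho(t)$ whenever $\sum_{n\ge1}|v_n|^{2/3}/n<\infty$. By the Hausdorff–Young and Hölder inequalities, this extends Cuccagna's theorem to every periodic $V\in L^p_{\rm loc}$ with $p>1$. It fails for $p=1$ (Remark 5.2).

For irrational $\alpha$ with continued-fraction denominators $q_0=1,q_1,\dots$, put
$$\mathcal B(\alpha)=\sum_{j\ge0}\frac{\log(2q_{j+1})}{\sqrt{q_j}}.$$
For rational $\alpha$ put $\mathcal B(\alpha)=\infty$.

**Theorem C.** *For the Kronig–Penney potential $V=g\sum_{j\in\mathbb Z}\delta(x-j)$, $g\ne0$, and all $t>0$,*
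$$\|e^{-itH}\|_{1\to\infty}\asymp t^{-1/2}+t^{-1/3}+(1+t)^{-1/2}\,\mathcal B(\pi t/2).$$

So the estimate sought in [KM] is false: the norm is infinite at every $t\in\pi^{-1}\mathbb Q$. The norm is finite whenever $\pi t$ is neither rational nor Liouville, and the substitutes (1.3) hold at all times.

Section 2 proves Theorem A. It is independent of Sections 3–6 and has its own notation.

## 2. Failure of dispersion for $d\ge2$

Put $\|f\|_{(s)}=\sum_{|\alpha|,|\beta|\le s}\|x^\alpha\partial^\beta f\|_2$. We construct approximate eigenfunctions whose error is smaller than any prescribed negative power of this norm.

**Proposition 2.1.** *Let $d\ge2$, let $V_0$ be a real trigonometric polynomial, and let $s,m\ge1$ be integers. Along a sequence $R\to\infty$ there are real trigonometric polynomials $V$, real numbers $E$ and Schwartz functions $f$ such that*
$$\|V-V_0\|_{C^s}\to0,\quad\|f\|_2=1,\quad\|f\|_{(s)}\lesssim R^{s(s+4)},\quad\|(-\Delta+V-E)f\|_2\lesssim R^{-m},$$
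*with constants independent of $R$.*

**Proof of Theorem A.** Let $\mathcal U_{s,K}$ be the set of smooth real periodic $V$ for which some real $E$ and some Schwartz $f$ satisfy
$$\|f\|_2=1,\qquad\|(H-E)f\|_2<(2\|f\|_{(s)})^{-K}.\tag{2.1}$$
This set is open, and it decreases as $s$ increases. Proposition 2.1, with any $s'\ge s$ and $m>Ks'(s'+4)$, shows that every real trigonometric polynomial is a $C^{s'}$-limit of its elements. Hence $\mathcal U_{s,K}$ is dense in $C^\infty$.

Fix $V$ in the dense $G_\delta$ set $\bigcap_{s,K}\mathcal U_{s,K}$. For positive integers $\ell,q$, let $\Phi(f)$ be the $q$-th root of the integral in (1.1). It is a supremum of continuous seminorms on Schwartz space. By the Banach–Steinhaus theorem, either $\Phi=\infty$ on a dense $G_\delta$ set, or $\Phi(f)\le C\|f\|_{(s)}$ for some $C$ and some $s\ge\ell$.

Suppose the latter. Take $f$ as in (2.1) and put $A=2\|f\|_{(s)}\ge2$. For $t\le A^K/2$ we have $|\langle f,e^{-itH}f\rangle|\ge1/2$, hence $\|\langle x\rangle^{-\ell}e^{-itH}f\|_2\gtrsim A^{-1}$. Therefore
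$$A^{K/q-1}\lesssim\Phi(f)\lesssim A$$
with constants independent of $K$. This is impossible for large $K$.

Intersecting over integers $\ell,q$ gives (1.1), since the integrand is bounded. The last assertions follow from $\|\langle x\rangle^{-d}u\|_2\lesssim\|u\|_p$. ∎

**Proof of Proposition 2.1.** We couple one plane wave to many others of almost the same energy, and choose the couplings so that the resulting Schur complement vanishes to order $m$ in the quasimomentum. We may assume that $V_0$ has mean zero. Let $G\subset\mathbb Z^d\setminus\{0\}$ be its set of frequencies, and put $M=4m$.

*Step 1: Taylor polynomials.* Let $\mathcal P$ be the space of real polynomials of degree at most $m$ in $\sigma\in\mathbb R^d$. Let $\mathcal J$ denote the Taylor polynomial of degree $m$ at $0$. The polynomials
$$\mathcal J\frac1{c+\omega\cdot\sigma},\qquad c\in\mathbb R\setminus\{0\},\quad\omega\in S^{d-1},$$
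span $\mathcal P$. Indeed, varying $c$ separates the powers $(\omega\cdot\sigma)^l$, and these span the homogeneous polynomials of degree $l$.

The family is symmetric about $0$, as one sees by replacing $(c,\omega)$ with $(-c,-\omega)$. So there are pairs $(c_j,\omega_j)$, $1\le j\le N$, whose polynomials $P_j$ have $0$ in the interior of their convex hull. This property survives small changes of the $\omega_j$.

*Step 2: directions.* Add a unit vector $\omega_0$ and put $c_0=0$. Perturb $\omega_0,\dots,\omega_N$ to rational unit vectors such that:

1. no two are parallel, and $\omega_j\cdot g\ne0$ for all $j$ and all $g\in G$;
2. $|\sum n_j\omega_j|\ne1$ for every $n\in\mathbb Z^{N+1}$ with $\sum n_j=1$ and $1<\sum|n_j|\le2M+1$.

These conditions exclude finitely many proper analytic subsets of the connected manifold $(S^{d-1})^{N+1}$. To see properness in condition 2, take $\omega_j=\pm\omega_0$ with signs that make all $n_j\omega_j$ point the same way. Rational points are dense in the sphere, so the choice is possible.

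By condition 1 there are $g_j\in\mathbb Z^d\setminus\{0\}$ with $g_j\cdot\omega_j=0$ and $g_j\cdot\omega_l\ne0$ for $l\ne j$.

The nonnegative combinations of the $P_j$ fill $\mathcal P$. Applying this to $\omega_0\cdot\sigma-\sum P_j$ gives numbers $a_j^*\ge1$ with
$$\sum_{j=1}^Na_j^*P_j=\omega_0\cdot\sigma.\tag{2.2}$$

*Step 3: the potential.* Let $R$ be a large integer such that every $\xi_j=R\omega_j$ lies in $\mathbb Z^d$. Set $E=R^2-R^{-1/2}$ and
$$V=V_0+R^{-1/4}\sum_{j=0}^N\sqrt{2b_j}\,|g_j|\cos(g_j\cdot x)+2\epsilon\sum_{j=1}^N\sqrt{a_j}\cos\big((\xi_j-\xi_0)\cdot x\big).$$
Here $|b_j-1|\le\frac12$ and $|a_j-a_j^*|\le\frac12$. All estimates below are uniform in $a$ and $b$. In Step 5 we take $\epsilon=R^{-s-1}$, so that $\|V-V_0\|_{C^s}\to0$.

At quasimomentum $\tau$, the operator $H-E$ acts on Fourier coefficients by the matrix
$$D_\xi(\tau)\delta_{\xi\xi'}+\hat V(\xi-\xi'),\qquad D_\xi(\tau)=(\xi+\tau)\cdot(\xi+\tau)-E,\qquad\xi,\xi'\in\mathbb Z^d.\tag{2.3}$$
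Call the elements of $G\cup\{\pm g_j\}\cup\{\pm(\xi_j-\xi_0):j\ge1\}$ *steps*. Let $Z=\{\xi_0,\dots,\xi_N\}$, let $\Lambda$ be the set of points at most $M$ steps from $Z$, and let $Q=\Lambda\setminus Z$.

The cardinality of $\Lambda$ is bounded independently of $R$. Each of its points has the form
$$\xi=R\sum n_j\omega_j+h,\qquad\sum n_j=1,\quad\sum|n_j|\le2M+1,\quad h\in\mathbb Z^d,\quad|h|\lesssim1.$$
Call $\xi$ *near* if it has such a representation $\xi=\xi_j+h$ with $h\cdot\omega_j=0$. Then $|\xi|^2-R^2=|h|^2$. By condition 2, all other points of $\Lambda$ satisfy $\big||\xi|^2-R^2\big|\gtrsim R$.

For large $R$, condition 1 shows that $V_0$ has no matrix element between two near points. By condition 2, the only nonzero matrix elements of $V$ within $Z$ are $\epsilon\sqrt{a_j}$, between $\xi_0$ and $\xi_j$.

*Step 4: elimination of $Q$.* In this step allow complex parameters $|\tau|\le R^{-5/4}$ and $|\epsilon|\le R^{-1/4}$. Then $D_\xi=|\xi|^2-R^2+O(R^{-1/4})$ on $\Lambda$. Put $w_\xi=|D_\xi|^{1/2}$ on $Q$ and $w_\xi=1$ on $Z$. Step 3 gives $w_\xi\gtrsim1$ and
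$$\frac{|\hat V(\xi-\xi')|}{w_\xi w_{\xi'}}\lesssim R^{-1/4}\qquad(\xi,\xi'\in\Lambda).$$
In block notation, define
$$X=(D_Q+V_{QQ})^{-1}V_{QZ}=\sum_{l\ge1}(-D_Q^{-1}V_{QQ})^{l-1}D_Q^{-1}V_{QZ},\qquad\Sigma=V_{ZQ}X.$$
The $l$-th term is bounded by $(CR^{-1/4})^l$, and it vanishes in rows more than $l$ steps from $Z$. Its product with $V_{ZQ}$ is bounded by $(CR^{-1/4})^{l+1}$. Hence $X$ and $\Sigma$ are bounded and holomorphic in $(\tau,\epsilon)$, and
$$\text{the rows of $X$ exactly $M$ steps from $Z$ are }O(R^{-m}),\tag{2.4}$$
$$\Sigma(\tau,\epsilon)=V_{ZQ}D_Q^{-1}V_{QZ}+O(R^{-3/4})=O(R^{-1/2}).\tag{2.5}$$

*Step 5: tuning the energies.* When $\epsilon=0$, only steps of bounded length occur. They cannot join two different $\xi_j$ inside $\Lambda$. So $\Sigma(0,0)$ is real, diagonal and independent of $a$.

In the leading term of (2.5), the two points $\xi_j\pm g_j$ contribute $R^{-1/2}b_j+O(R^{-1})$ to the $j$-th diagonal entry. The other neighbours of $\xi_j$ are not near and contribute $O(R^{-1})$. Thus
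$$R^{1/2}\Sigma_{jj}(0,0)=b_j+O(R^{-1/4}).$$
Now fix $\epsilon=R^{-s-1}$. The equations
$$R^{-1/2}-\Sigma_{jj}(0,0)=\epsilon c_j\qquad(0\le j\le N)$$
have the form $b_j=1+O(R^{-1/4})$, with right-hand sides continuous in $b$. Brouwer's theorem gives a solution $b$, which we fix.

Put $\tau=\epsilon\sigma/(2R)$ with $\sigma\in\mathbb C^d$, $|\sigma|\le1$. By (2.5) and the Schwarz lemma on the domain of Step 4,
$$\Sigma(\tau,\epsilon)-\Sigma(0,0)=O(R^{-1/2}\cdot\epsilon R^{1/4}).$$
Also $D_{\xi_j}(\tau)=R^{-1/2}+\epsilon\,\omega_j\cdot\sigma+O(\epsilon^2)$. So the Schur complement $\mathcal M=D_Z+V_{ZZ}-\Sigma$ satisfies
$$\epsilon^{-1}\mathcal M=\operatorname{diag}(c_j+\omega_j\cdot\sigma)+\sum_{j=1}^N\sqrt{a_j}\,(e_0e_j^T+e_je_0^T)+O(R^{-1/4}),$$
where $e_0,\dots,e_N$ is the standard basis of $\mathbb C^Z$.

*Step 6: flattening.* For $|\sigma|\le\frac12\min(1,|c_1|,\dots,|c_N|)$, the block of $\epsilon^{-1}\mathcal M$ with indices $1,\dots,N$ has a bounded inverse. Hence there are a vector $\psi$ with $\psi_0=1$ and a scalar $F$ such that
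$$\mathcal M\psi=\epsilon Fe_0,\qquad F(\sigma,a)=\omega_0\cdot\sigma-\sum_{j=1}^N\frac{a_j}{c_j+\omega_j\cdot\sigma}+O(R^{-1/4}).$$
Both are uniformly bounded, holomorphic in $\sigma$ and continuous in $a$. Both are real for real $\sigma$.

Let $T$ be a linear right inverse of $a\mapsto\sum a_jP_j$. By (2.2) and Cauchy's estimates,
$$\mathcal JF(\cdot,a^*+TP)=-P+O(R^{-1/4})$$
for $P$ in a small fixed closed ball of $\mathcal P$. By Brouwer's theorem, the left side vanishes for some $P$. Fix the corresponding $a$. Then
$$|F(\sigma,a)|\lesssim|\sigma|^{m+1}.\tag{2.6}$$

*Step 7: the wave packet.* Let $\phi(\sigma)$ equal $\psi$ on $Z$, $-X\psi$ on $Q$, and $0$ on $\mathbb Z^d\setminus\Lambda$. Apply the matrix (2.3) to $\phi$. On $\Lambda$ the result is $\epsilon Fe_0$. Outside $\Lambda$ it has boundedly many nonzero entries, and these involve only the rows in (2.4). By (2.6), the result has norm $O(R^{-m})$ when $|\sigma|\le1/R$.

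Fix a nonzero $\beta\in C_c^\infty(\{|\sigma|<1\})$. Define $f$ by
$$\hat f\Big(\xi+\frac{\epsilon\sigma}{2R}\Big)=\beta(R\sigma)\,\phi_\xi(\sigma)\qquad(\xi\in\Lambda,\ |\sigma|<1/R),$$
and $\hat f=0$ elsewhere. Since $\phi_{\xi_0}=1$, Plancherel's theorem gives $\|(H-E)f\|_2\lesssim R^{-m}\|f\|_2$.

The function $\hat f$ consists of boundedly many bumps at scale $R^{-s-3}$, centred at points of size $O(R)$. Therefore $\|f\|_{(s)}\lesssim R^sR^{s(s+3)}\|f\|_2$. Normalizing $f$ completes the proof. ∎

## 3. Floquet theory on the line

From now on $V$ is a real $1$-periodic measure. Subtracting a constant, we assume $v_0=0$. In Sections 3–5, constants may depend on $V$.

We use standard Floquet theory, which is valid for such potentials [HM, Ko]. Let $H_\theta$ be the operator on $L^2(0,1)$ with the condition $u(x+1)=e^{i\theta}u(x)$. Its eigenvalues $\lambda_1(\theta)\le\lambda_2(\theta)\le\cdots$ are even and $2\pi$-periodic in $\theta$, and simple for $\theta\notin\pi\mathbb Z$. They are the solutions of $D(z)=2\cos\theta$, where the discriminant $D$ is entire and real on $\mathbb R$. Let $P_j(\theta;x,y)$ be the kernel of the $j$-th eigenprojection, extended quasiperiodically to $\mathbb R^2$.

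Choose an even nonnegative $\chi\in C_c^\infty(-2,2)$ with $\sum_n\chi(\cdot-n\pi)=1$. Then $\chi=1$ on $[-1,1]$. For $n\ge0$ set
$$K_n(t,x,y)=\frac1{2\pi}\int\chi(\tau)\sum_{j\in\{n,n+1\}}e^{-it\lambda_j(n\pi+\tau)}P_j(n\pi+\tau;x,y)\,d\tau,$$
omitting $j=0$. The weights on each band add up to $1$. So the operators with kernels $K_n$ sum strongly to $e^{-itH}$. This grouping keeps the two sides of each gap together.

We use van der Corput's lemma [St, Ch. VIII] in the following form. If $|\phi^{(k)}|\ge L$ on an interval, where $k\in\{1,2,3\}$, then
$$\Big|\int e^{i\phi}g\Big|\lesssim L^{-1/k}\big(\sup|g|+\operatorname{Var}g\big).\tag{3.1}$$
For $k=1$ we also require $\operatorname{Var}\phi'\lesssim L$; that case is an integration by parts.

The operators $e^{-i\theta x}H_\theta e^{i\theta x}$ form a self-adjoint analytic family of type (B) with compact resolvent. By Rellich's theorem [Ka, Ch. VII], their eigenvalues and normalized periodic eigenfunctions can be arranged in branches $\mu(\theta)$, $u(\cdot,\theta)$ analytic on $\mathbb R$. The eigenfunctions are analytic in the form domain $H^1$, hence also in the uniform norm. On each interval $[l\pi,(l+1)\pi]$, each $\lambda_j$ coincides with one branch.

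The next fact is due to Korotyaev for regular potentials (see [Cu, Theorem 3.4]). We adapt the Herglotz-function proof in [DFY].

**Lemma 3.1.** *For every branch, $\mu''$ and $\mu'''$ have no common zero. Consequently $|K_n|\le C_n(1+t)^{-1/3}$ for each $n$.*

*Proof.* Suppose $\mu'(\theta_0)=0$. Differentiating $D(\mu(\theta))=2\cos\theta$ gives first $\sin\theta_0=0$ and then $D'(\mu)\mu''=\pm2$ at $\theta_0$.

Suppose instead that $\mu'(\theta_0)\ne0$, and put $E=\mu(\theta_0)$. On the upper half-plane $\mathbb C_+$, $D$ omits $[-2,2]$. So there is a holomorphic $\kappa:\mathbb C_+\to\mathbb C_+$ with $2\cos\kappa=D$. Near $E$, it equals the local inverse of $\mu$, up to a sign and a real constant.

The Herglotz measure $\eta$ of $\kappa$ therefore vanishes near $E$. It is not zero, because $|D|>2$ below the spectrum. Hence
$$\kappa'''(E)=6\int(z-E)^{-4}\,d\eta(z)>0.$$
But $\mu''(\theta_0)=\mu'''(\theta_0)=0$ would force the third derivative of the inverse to vanish.

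Finally, $P_j=e^{i\theta(x-y)}u(x,\theta)\overline{u(y,\theta)}$. Apply (3.1) with $k=2$ or $k=3$ on finitely many intervals. ∎

## 4. The kernel at high energy

Write $r=x-y$. Take $n\ge n_1$, where $n_1=n_1(V)$ is large. The symbol $\mathcal O(B)$ denotes a function holomorphic in $|\tau|<5/2$ and $O(B)$ there, uniformly in $x,y$. Its derivatives on $[-2,2]$ are also $O(B)$. A superscript $0$ refers to $V=0$.

At $\theta=n\pi+\tau$ define
$$\lambda_+=\lambda_{n+1}=a+\Omega,\qquad\lambda_-=\lambda_n=a-\Omega,$$
$$\Pi=e^{-i\tau r}(P_{n+1}+P_n),\qquad M=e^{-i\tau r}\,\Omega\,(P_{n+1}-P_n).$$

**Lemma 4.1.** *We have $a=\pi^2n^2+\tau^2+\mathcal O(1/n)$ and $\Omega=\sqrt{\gamma^2+s(\tau)^2}$, where $s$ is odd and real on the real axis, and*
$$s=2\pi n\tau\,(1+\mathcal O(n^{-2})),\qquad 0\le\gamma=|v_n|+O(1/n).$$
*Moreover,*
$$\Pi=2\cos(n\pi r)+\mathcal O(1/n),\qquad M=m+s\,\big(2i\sin(n\pi r)+\mathcal O(1/n)\big).$$
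*Here $m=m(x,y)$ is independent of $\tau$, $|m|\lesssim\gamma$, and*
$$m=m_0+O(1/n),\qquad m_0=v_ne^{in\pi(x+y)}+v_{-n}e^{-in\pi(x+y)}.$$

*Proof.* By quasiperiodicity we may take $x,y\in[0,1]$. For $0\le r\le1$, the free resolvent kernel at $z=w^2$ is
$$G^0=\frac{e^{i\theta}\sin wr+\sin w(1-r)}{2w(\cos w-\cos\theta)}.$$
On the contour $\Gamma=\{w^2:|w-n\pi|=3\}$, and for complex $|\tau|\le5/2$, this gives $G^0=O(1/n)$.

So the Born series $G=G^0-G^0VG^0+\cdots$ converges uniformly on $\Gamma$. Its second term is $O(n^{-2})$, and the remaining terms total $O(n^{-3})$. The same holds for $cV$ with $0\le c\le1$. By continuity in $c$, the contour encloses exactly $\lambda_n$ and $\lambda_{n+1}$ when $\tau$ is real.

Put $z_0=\pi^2n^2+\tau^2$ and
$$R_j=-\frac1{2\pi i}\oint_\Gamma(z-z_0)^jG\,dz\qquad(j=0,1,2).$$
Then $R_j=R_j^0+R_j^1+\mathcal O(n^{j-2})$, where $R_j^1=\mathcal O(n^{j-1})$ is linear in $V$. Its trace vanishes, because $\int_0^1G^0(x,u)G^0(u,x)\,dx$ is independent of $u$ and $v_0=0$. The free eigenvalues are $z_0\pm2\pi n\tau$. Therefore
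$$a=z_0+\tfrac12\operatorname{tr}R_1=z_0+\mathcal O(1/n),$$
$$\Omega^2=\tfrac12\operatorname{tr}R_2-(\tfrac12\operatorname{tr}R_1)^2=(2\pi n\tau)^2+\mathcal O(1).$$
Put $\gamma=\Omega(0)$. Since $\Omega^2$ is even, $\Omega^2-\gamma^2=(2\pi n\tau)^2(1+\mathcal O(n^{-2}))$. Taking a square root defines $s$.

Next, $\Pi=e^{-i\tau r}R_0$ has the stated form, and
$$M=e^{-i\tau r}\big(R_1-(a-z_0)R_0\big)=4\pi in\tau\sin(n\pi r)+\mathcal O(1).$$
Subtracting $m=M|_{\tau=0}$ and dividing by $s$ gives the formula for $M$.

At $\tau=0$, the residue theorem gives
$$R_1^1=\int_{[0,1)}4\cos\big(n\pi(x-u)\big)\cos\big(n\pi(u-y)\big)\,dV(u)=m_0.$$
So $m=m_0+O(1/n)$. The operators on $L^2(0,1)$ with kernels $m$ and $m_0$ have norms $\gamma$ and $|v_n|$, which gives the formula for $\gamma$. Finally, Cauchy–Schwarz gives $|m|\le\gamma\,\Pi(x,x)^{1/2}\Pi(y,y)^{1/2}\lesssim\gamma$, with $\Pi$ evaluated at $\tau=0$. ∎

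Set
$$\nu=\frac{|r|}{2\pi t},\qquad h=1+|n-\nu|,\qquad\Lambda=t+\frac1t,\qquad N=N(t,r)=n_1\Lambda^9(1+|r|).$$

**Lemma 4.2.** *The difference $E_n=K_n-K_n^0$ satisfies the following bounds.*

*(a) If $t\le1$, then $|E_n|\lesssim t^{-1/3}n^{-2/3}h^{-1/3}$.*

*(b) If $t\ge1$, then $|E_n|\lesssim t^{-1/3}$.*

*(c) If $t\ge1$ and $h\ge2$, then $|E_n|\lesssim t^{-1/2}n^{-1/4}h^{-3/4}$.*

*(d) If $n>N$, then*
$$E_n=-\frac{e^{-i\pi^2n^2t}}{4\pi n}\Big(2|v_n|J_1(t|v_n|)\cos(n\pi r)+iJ_0(t|v_n|)\,m_0\Big)+O\Big(\frac{\Lambda^2(1+|r|)^{1/3}}{n^{4/3}}\Big).$$

*Proof.* We have
$$K_n=\frac1{2\pi}\sum_\pm\int e^{i\phi_\pm}\chi p_\pm\,d\tau,\qquad\phi_\pm=\tau r-t\lambda_\pm,\qquad p_\pm=\tfrac12(\Pi\pm M/\Omega).$$
We estimate on $0<\tau<2$; negative $\tau$ is handled by reflection. We drop the subscript $\pm$.

The functions $1-s/\Omega$, $\gamma/\Omega$ and $\Omega-s$ are nonnegative, nonincreasing and $O((1+n\tau)^{-1})$. Write $[g]_\delta$ for the supremum of $|g|$ plus the variation of $g$ on $[\delta,2]$. Lemma 4.1 gives
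$$[p-p^0]_\delta+[\lambda-\lambda^0]_\delta\lesssim(1+n\delta)^{-1}.$$
In particular, $\chi p$ has bounded supremum and variation. The integrand of $E_n$ is $e^{i\phi^0}g$, where
$$g=\chi\,(e^{-it(\lambda-\lambda^0)}p-p^0),\qquad|g|\lesssim1,\qquad[g]_\delta\lesssim\frac{1+t}{1+n\delta}.$$
If $h\ge2$, then $|(\phi^0)'|\ge t(2\pi|n-\nu|-4)\ge th$. So (3.1) gives
$$\Big|\int_\delta^2e^{i\phi^0}g\Big|\lesssim\frac{1+t}{th(1+n\delta)}\qquad(h\ge2).\tag{4.1}$$

*(a)* Take $\delta=\min(2,4/(th))$. On $(0,\delta)$ use $|g|\lesssim(n\tau)^{-2/3}$. If $\delta<2$, then $h>2$, and (4.1) bounds the rest by $(th)^{-1}(n\delta)^{-2/3}$. Both parts are $O(n^{-2/3}(th)^{-1/3})$.

*(b)* Let $\rho=(2\pi n)^2\gamma^2/\Omega^3$, a nonincreasing function of $\tau$. Direct differentiation gives
$$\Omega''=\frac{\gamma^2s'^2}{\Omega^3}+\frac{ss''}\Omega,\qquad\Omega'''=-\frac{3\gamma^2s'^3s}{\Omega^5}+\frac{3\gamma^2s's''}{\Omega^3}+\frac{ss'''}\Omega .$$
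Since $s'',s'''=O(1/n)$,
$$\lambda''=2\pm\rho\,(1+O(n^{-2}))+O(1/n).\tag{4.2}$$
Thus $|\lambda''|\ge1/2$ on the intervals where $\rho\le1$ or $\rho\ge3$.

On the interval where $1\le\rho\le3$, we have $(\Omega/\gamma)^3=(2\pi n)^2/(\rho\gamma)\gtrsim n^2$, so $s\asymp\Omega$. There the first term of $\Omega'''$ has size comparable to $n/s\gtrsim1$, while all other terms of $\lambda'''$ are $O(1/n)$. Hence (3.1) gives $|K_n|\lesssim t^{-1/3}$. It also gives $|K_n^0|\lesssim t^{-1/2}$.

*(c)* We have
$$\lambda'-(\lambda^0)'=\mp2\pi n(1-s/\Omega)+O(1/n),$$
and the error also has variation $O(1/n)$. On the interval where $2\pi n(1-s/\Omega)\le h/2$, it follows that $|\phi'|\ge th/4$ and $\operatorname{Var}\phi'\lesssim th$. This interval contributes $O(1/(th))$ to $K_n$.

On the complementary interval, $\gamma^2/\Omega^2\ge1-s/\Omega\ge h/(4\pi n)$. Since $\gamma\lesssim1$, we get $\rho\gtrsim n^{1/2}h^{3/2}$ there. By (4.2) and (3.1), this interval contributes $O(t^{-1/2}n^{-1/4}h^{-3/4})$. Also $|K_n^0|\lesssim1/(th)$. Thus
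$$|E_n|\lesssim(th)^{-1}+t^{-1/2}n^{-1/4}h^{-3/4}.$$
On the other hand, $|g|\lesssim1$ and (4.1) with $\delta=(nh)^{-1/2}$ give $|E_n|\lesssim(nh)^{-1/2}$. The geometric mean of $(th)^{-1}$ and $(nh)^{-1/2}$ is $t^{-1/2}n^{-1/4}h^{-3/4}$. This proves (c).

*(d)* Here $h\ge n/2$. Take $\delta=n^{-2/3}(1+|r|)^{-1/3}$, so that $1/n\le\delta\le1$. By (4.1), the region $|\tau|\ge\delta$ contributes $O(\Lambda/(n^2\delta))$.

With $W=\sqrt{\gamma^2+\sigma^2}$, define
$$\Psi(\sigma;\gamma,m)=2\cos(n\pi r)\cos tW+\big(2\sigma\sin(n\pi r)-im\big)\frac{\sin tW}W .$$
Lemma 4.1 gives $\sum_\pm e^{\mp it\Omega}p_\pm=\Psi(s;\gamma,m)+O(1/n)$. The function $\Psi$ is bounded when $|m|\lesssim\gamma$. For bounded $m$, it is Lipschitz in $(\sigma,\gamma,m)$ with constant $O(\Lambda^2)$. So on $|\tau|\le\delta$, the integrand of $2\pi E_n$ equals
$$e^{-i\pi^2n^2t}\,\Psi_*(2\pi n\tau)+O\big(\Lambda^2(1+|r|)\delta\big),\qquad\Psi_*=\Psi(\cdot\,;|v_n|,m_0)-\Psi(\cdot\,;0,0).$$

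On each half-line $\pm\sigma\ge S$, the function $\Psi_*$ is a sum of $e^{it\sigma}$ and $e^{-it\sigma}$ times amplitudes of supremum and variation $O((1+t)/S)$. This follows from the same monotonicity as for $g$. Hence the improper integral of $\Psi_*$ over $|\sigma|\ge S$ is $O(\Lambda/S)$. Taking $S=2\pi n\delta$, we obtain
$$E_n=\frac{e^{-i\pi^2n^2t}}{4\pi^2n}\int_{\mathbb R}\Psi_*\,d\sigma+O\Big(\Lambda^2(1+|r|)\delta^2+\frac\Lambda{n^2\delta}\Big).$$
The error has the stated size.

The odd part of $\Psi_*$ integrates to zero. The Mehler–Sonine formula $J_0(u)=\frac2\pi\int_0^\infty\sin(u\cosh v)\,dv$, $u>0$, gives
$$\int_{\mathbb R}\frac{\sin tW}W\,d\sigma=\pi J_0(\gamma t),\qquad\int_{\mathbb R}(\cos tW-\cos t\sigma)\,d\sigma=-\pi\gamma J_1(\gamma t).$$
For the second identity, subtract $\int\sigma^{-1}\sin t\sigma\,d\sigma=\pi$ from the first and differentiate in $t$. This is justified because the differentiated integral converges locally uniformly in $t>0$, by the tail bound above. Substituting these identities proves (d). ∎

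Let $A_t^{>N}$ and $B_t^{>N}$ denote the parts of the two series with $|n|>N$.

**Proposition 4.3.** *The operator $e^{-itH}$ has a locally square-integrable kernel. Almost everywhere, with $N=N(t,x-y)$,*
$$K(t,x,y)=-\frac1{4\pi}\Big(A_t^{>N}(x-y)+iB_t^{>N}(x+y)\Big)+O(\varrho(t)).\tag{4.3}$$

*Proof.* The terms $K_n$ with $n<n_1$ total $O(\varrho)$ by Lemma 3.1. Next,
$$\sum_{n=n_1}^LK_n^0=\frac1{2\pi}\int e^{ikr-itk^2}\sum_{n_1\le|n|\le L}\chi(k-n\pi)\,dk=O(t^{-1/2})$$
uniformly in $L$, since the amplitude has bounded supremum and variation.

For fixed $0<\vartheta<1$, splitting the sum at $n=2(1+\nu)$ gives
$$\sum_{1\le n\le N}n^{-\vartheta}(1+|n-\nu|)^{\vartheta-1}\lesssim1+\log\frac N{1+\nu}\lesssim\log\Lambda .$$
At most two values of $n$ have $h<2$. So Lemma 4.2(a)–(c) gives
$$\sum_{n_1\le n\le N}|E_n|\lesssim\begin{cases}t^{-1/3}\log\Lambda,&t\le1,\\ t^{-1/3}+t^{-1/2}\log\Lambda,&t\ge1.\end{cases}$$
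Both bounds are $O(\varrho)$.

For $n>N$, the errors in Lemma 4.2(d) sum to $O(\Lambda^{-1})=O(\varrho)$. The main terms sum, in $L^2_{\rm loc}(\mathbb R^2)$, to the main term of (4.3). The remainders of the partial sums are uniformly $O(\varrho)$, and this bound passes to their distributional limit. ∎

## 5. Proof of Theorem B

**Lemma 5.1.** *Let $F(z)=\sum_{n\ne0}c_ne^{i\pi nz}$ with $|c_n|\le b/|n|$. Then its symmetric partial sums are bounded by $\|F\|_\infty+2b$, and $\|F\|_{L^2(0,2)}+\|F\|_{\rm BMO}\lesssim b$.*

*Proof.* A partial sum differs from the corresponding Fejér mean by at most $2b$. The $L^2$ bound is Parseval's identity, and it controls the mean oscillation on intervals of length at least $1$. On a shorter interval $I$, the terms with $|n|\le1/|I|$ have total oscillation $O(b)$. The remaining terms have $L^2(0,2)$ norm $O(b|I|^{1/2})$. ∎

The $v_n$ are bounded, and $|J_0(u)|+|J_1(u)|\lesssim\min(1,u^{-1/2})$. So Lemma 5.1 applies to $A_t$, $B_t$ and their tails with $b=C(1+t)^{-1/2}$. Note that $b\log\Lambda\lesssim\varrho$.

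**Upper bounds.** The $L^1\to L^\infty$ norm is the essential supremum of $|K|$. Thus (4.3) and Lemma 5.1 give the upper bound in (1.2).

Fix $y$. As $x$ ranges over an interval of length at most $1$, the cutoff $N(t,x-y)$ varies by a factor of at most $2$. Freezing it therefore changes the series in (4.3) by $O(b)$. By Lemma 5.1, $K(t,\cdot,y)$ has mean oscillation $O(\varrho)$ on such intervals, and $L^2$ norm $O(\varrho)$ on unit intervals. Hence $\|K(t,\cdot,y)\|_{\rm BMO}\lesssim\varrho$. Minkowski's inequality gives the $L^1\to\mathrm{BMO}$ bound.

Let $\#$ denote the sharp maximal function. The map $f\mapsto(e^{-itH}f)^\#$ is bounded on $L^2$, and from $L^1$ to $L^\infty$ with norm $O(\varrho)$. Apply Marcinkiewicz interpolation and the Fefferman–Stein inequality $\|u\|_p\lesssim\|u^\#\|_p$, valid for $u\in L^2$ and $2\le p<\infty$ [FS]. This gives the remaining upper bound in (1.3).

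**The spectrum has a gap.** This is Borg's theorem; we include a proof for measures. Suppose $\sigma(H)=[E_0,\infty)$. The function $\kappa$ of Lemma 3.1 extends continuously to $\mathbb R$. The difference $\kappa-\kappa(E_0)$ is positive on $(E_0,\infty)$ and positive imaginary on $(-\infty,E_0)$. Its argument is bounded and harmonic in $\mathbb C_+$, so
$$\kappa(z)-\kappa(E_0)=c\sqrt{z-E_0},\qquad c>0.$$
The periodic and antiperiodic eigenvalues are therefore the numbers $E_0+(l\pi/c)^2$. By Lemma 4.1, the large ones are $\pi^2n^2\pm\gamma+O(1/n)$, with $\gamma$ bounded. This forces $c=1$, $\gamma=0$ for large $n$, and $E_0=0$.

The constant function has periodic form value $v_0=0$. It is thus a ground state, which forces $V=0$. This contradicts the hypothesis.

**The lower bound $\varrho^{1-2/p}$, for $2\le p\le\infty$.** Fix a nonzero real $\beta\in C_c^\infty(-1,1)$.

For small $t$, choose $c_0$ with $H+c_0\ge0$ and put $f=\beta(\cdot/\ell)$. Then
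$$\big|\langle f,e^{-it(H+c_0)}f\rangle-\|f\|_2^2\big|\le t\,\|(H+c_0)^{1/2}f\|_2^2\lesssim t(1+\ell^{-2})\|f\|_2^2.$$
Take $\ell=C\sqrt t$ with $C$ large, and $t\le t_0$ with $t_0$ small. Then $|\langle f,e^{-itH}f\rangle|\gtrsim\ell$. Dividing by $\|f\|_{p'}^2$ gives $\|e^{-itH}\|_{p'\to p}\gtrsim\ell^{-(1-2/p)}$.

For $t\ge t_0$, take a branch $\mu$ through the bottom of the spectrum. It is bounded on $\mathbb R$, since it cannot cross a gap. So $\mu''(\theta_0)=0$ for some $\theta_0$. With $\delta=ct^{-1/3}$ and $c$ small, put
$$f(x)=\int\beta\Big(\frac{\theta-\theta_0}\delta\Big)e^{i\theta x}u(x,\theta)\,d\theta.$$
Integration by parts gives $|f(x)|\lesssim\delta(1+\delta|x|)^{-2}$, so $\|f\|_{p'}\lesssim\delta^{1/p}$. Let $l$ be an integer nearest to $t\mu'(\theta_0)$. Then
$$|\langle f(\cdot-l),e^{-itH}f\rangle|=2\pi\Big|\int\beta\Big(\frac{\theta-\theta_0}\delta\Big)^2e^{i\theta l-it\mu(\theta)}d\theta\Big|\gtrsim\delta,$$
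because the phase varies by only $O(\delta+t\delta^3)$ on the support. Hence $\|e^{-itH}\|_{p'\to p}\gtrsim\delta^{1-2/p}$.

**The remaining lower bound in (1.2).** For $|r|\le1$, the terms of $A_t$ and $B_t$ with $|n|\le N$ total $O(b\log\Lambda)=O(\varrho)$. By (4.3),
$$|A_t(r)+iB_t(z)|\lesssim\|K\|_\infty+\varrho\lesssim\|K\|_\infty\qquad\text{for a.e. }(r,z)\in[-1,1]^2.$$
Both series have mean zero on $[-1,1]$. Averaging in $z$, and separately in $r$, gives $\|A_t\|_\infty+\|B_t\|_\infty\lesssim\|K\|_\infty$. ∎

**Remark 5.2.** The sequence $v_n=1/\log(2+|n|)$ is even, convex for $n\ge0$, and tends to zero. It is therefore the Fourier sequence of an integrable function. At $t=2/\pi$, the partial sums of $B_t(0)$ diverge. By Lemma 5.1 and (1.2), $e^{-itH}$ does not map $L^1$ to $L^\infty$ for this potential and this time.

## 6. Proof of Theorem C

Write $e(u)=e^{2\pi iu}$ and
$$F_\alpha(\beta)=\sum_{n\ne0}\frac{e(\alpha n^2+\beta n)}{|n|}.$$
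For the Kronig–Penney potential, $v_n=g$ for all $n$. The functions $J_0$ and $J_1$ have no common zero, and their asymptotics give $|J_0(u)|+|J_1(u)|\asymp(1+u)^{-1/2}$. Hence
$$\|A_t\|_\infty+\|B_t\|_\infty\asymp(1+t)^{-1/2}\|F_{\pi t/2}\|_\infty .$$
Theorem C now follows from (1.2) and the next proposition. Pointwise convergence of such series was studied by Rivoal and Seuret [RS], and was characterized at $\beta=0$ by Chamizo, Córdoba and Ubis [CCU]. As in [CCU], we split the series at the $q_j$. The additional step is to choose $\beta$ so that the blocks do not cancel.

**Proposition 6.1.** *$\|F_\alpha\|_\infty\asymp\mathcal B(\alpha)$, with absolute constants.*

*Proof.* We use Weyl's inequality [Mo, Ch. 3]: if $(p,q)=1$ and $|\alpha-p/q|\le q^{-2}$, then, uniformly in $\beta$,
$$\Big|\sum_{1\le n\le X}e(\alpha n^2+\beta n)\Big|\lesssim\frac X{\sqrt q}+\sqrt{(X+q)\log2q}.\tag{6.1}$$

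*Gauss sums.* For $(p,q)=1$ and $b\in\mathbb Z$, let $G(b)=\sum_{n\bmod q}e((pn^2+bn)/q)$. If $p\bar p\equiv1\pmod q$, shifting $n$ gives
$$G(b+2h)=e\big(-\bar p\,h(h+b)/q\big)\,G(b).$$
By Parseval's identity, the mean of $|G(b)|^2$ is $q$. So $|G(b)|\ge\sqrt q$ for all $b$ of one parity.

Fix $\varepsilon>0$. Apply (6.1) to each fixed nonzero integer multiple of $\bar p\,h(h+b)/q$. By Weyl's criterion, these phases, for $1\le h\le q^{1/2+\varepsilon}/4$, become equidistributed modulo $1$ as $q\to\infty$, uniformly in $p$ and $b$. Consequently:

(∗) If $q\ge Q_0(\varepsilon)$ and $|\zeta|=1$, every interval of length $q^{1/2+\varepsilon}$ contains an integer $b$ with $\operatorname{Re}(\zeta G(b))\ge\sqrt q/2$.

*Rational $\alpha$.* Let $\alpha=p/q$ and choose $b$ with $G(b)\ne0$. At $\beta=b/q$, the sum over $|n|\le X$ is $2q^{-1}G(b)\log X+O_q(1)$. By Lemma 5.1, $F_\alpha\notin L^\infty$.

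*Upper bound.* Let $\alpha$ be irrational, with convergents $p_j/q_j$. Let $S(Y,X)$ be the part of the series with $Y\le|n|<X$. Write $p=p_j$, $q=q_j$ and $Q=q_{j+1}$. Partial summation in (6.1), with denominators $q$ and $Q$ respectively, gives
$$|S(Y,X)|\lesssim\frac{\log(X/Y)+\sqrt{\log2q}}{\sqrt q}\qquad(q\le Y\le X),\tag{6.2}$$
$$|S(Y,Q)|\lesssim\frac{\sqrt{Q\log2Q}}Y\qquad(1\le Y\le Q).\tag{6.3}$$
By (6.2), $|S(q,Q)|\lesssim q^{-1/2}\log2Q$. Summing over $j$ gives $\|F_\alpha\|_\infty\lesssim\mathcal B(\alpha)$.

*Lower bound.* Fix a small absolute $\varepsilon$, and then a large $Q_0$. Call $j$ *large* if $Q\ge\max(Q_0,q^{2/\varepsilon})$. The $q_j$ grow at least geometrically, so the other indices contribute $O(1)$ in total, both to $\mathcal B(\alpha)$ and to the series.

Let $j$ be large, let $b\in\mathbb Z$, and suppose that
$$|\beta-b/q|\le Q^{-1/2+\varepsilon}.\tag{6.4}$$
Split $S(q,Q)$ at $Q^\varepsilon$, $Q^{1/2-2\varepsilon}$ and $Q^{1/2+\varepsilon}$. Estimate the first and third pieces by (6.2), and the fourth by (6.3).

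In the second piece, replace $(\alpha,\beta)$ by $(p/q,b/q)$. Since $|\alpha-p/q|\le1/Q$, this costs $O(Q^{-\varepsilon})$. The numerators are then $q$-periodic with mean $G(b)/q$. Replacing them by their mean costs $O(qQ^{-\varepsilon})$. Since $Q^{-\varepsilon/2}\le1/q$, we obtain
$$S(q,Q)=(1-6\varepsilon)\frac{G(b)}q\log Q+O\Big(\varepsilon\frac{\log Q}{\sqrt q}\Big)+O_\varepsilon(q^{-1/3}),\tag{6.5}$$
where the first implied constant is absolute.

We now choose nested intervals of the form (6.4). At the first large index, if there is one, choose $b$ with $|G(b)|\ge\sqrt q$, and fix $\zeta$ with $\zeta G(b)=|G(b)|$.

Suppose the interval $I$ has been chosen at a large index with denominators $q,Q$. Let the next large index have denominators $q',Q'$. Then $q'\ge Q\ge Q_0$, and the middle half of $I$ has length at least $(q')^{-1/2+\varepsilon}$. By (∗), it contains a point $b'/q'$ whose Gauss sum satisfies $\operatorname{Re}(\zeta G(b'))\ge\sqrt{q'}/2$. The new interval lies in $I$, because $Q'\ge Q^{2/\varepsilon}$ and $Q_0$ is large.

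Take $\beta$ in all these intervals. For $\varepsilon$ small enough, (6.5) gives
$$\operatorname{Re}\big(\zeta S(1,q_J)\big)\ge c\sum_{j<J}\frac{\log(2q_{j+1})}{\sqrt{q_j}}-C\qquad\text{for every }J.$$
By Lemma 5.1, $\mathcal B(\alpha)\lesssim1+\|F_\alpha\|_\infty$. Since $\|F_\alpha\|_\infty\ge\|F_\alpha\|_{L^2(0,1)}>1$, the proof is complete. ∎

## References

- [BDFY] A. Black, D. Damanik, J. Fillman, G. Young, *Dispersive estimates for limit-periodic Schrödinger operators*, arXiv:2611.31497.
- [CCU] F. Chamizo, A. Córdoba, A. Ubis, *Fourier series in BMO with number theoretical implications*, arXiv:1812.08747.
- [Cu] S. Cuccagna, *Dispersion for Schrödinger equation with periodic potential in 1D*, Comm. Partial Differential Equations 33 (2008); arXiv:math/0611919.
- [CV] S. Cuccagna, N. Visciglia, *Strichartz estimates for Schrödinger equations with periodic potential in 1D*, arXiv:0712.3647.
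- [DDL] R. Duboscq, É. Durand-Simonnet, S. Le Coz, *Dispersion for the Schrödinger equation on the line with short-range array of delta potentials*, arXiv:2603.05098.
- [DFY] D. Damanik, J. Fillman, G. Young, *Optimal dispersion for discrete periodic Schrödinger operators*, arXiv:2505.14475.
- [Fi] N. E. Firsova, *On the time decay of a wave packet in a one-dimensional finite band periodic lattice*, J. Math. Phys. 37 (1996).
- [FS] C. Fefferman, E. M. Stein, *$H^p$ spaces of several variables*, Acta Math. 129 (1972).
- [HM] R. Hryniv, Ya. Mykytyuk, *1-D Schrödinger operators with periodic singular potentials*, Methods Funct. Anal. Topology 7 (2001).
- [Ka] T. Kato, *Perturbation Theory for Linear Operators*, 2nd ed., Springer, 1976.
- [KK] A. Komech, E. Kopylova, *On stability of solid state in the Schrödinger–Poisson–Newton model*, arXiv:2101.05315.
- [KM] M. Kaminaga, T. Mine, *Quantum diffusion in the Kronig–Penney model*, arXiv:1603.00084.
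- [Ko] E. Korotyaev, *Characterization of the spectrum of Schrödinger operators with periodic distributions*, Int. Math. Res. Not. (2003).
- [Mo] H. L. Montgomery, *Ten Lectures on the Interface between Analytic Number Theory and Harmonic Analysis*, AMS, 1994.
- [RS] T. Rivoal, S. Seuret, *Hardy–Littlewood series and even continued fractions*, J. Anal. Math. 125 (2015).
- [St] E. M. Stein, *Harmonic Analysis*, Princeton University Press, 1993.
- [Th] L. E. Thomas, *Time dependent approach to scattering from impurities in a crystal*, Comm. Math. Phys. 33 (1973).
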